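# A sequential cardinal without real-valued measurable cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** From a measurable cardinal we obtain a model in which the continuum is a sequential cardinal and there is no real-valued measurable cardinal. This settles a problem going back to Keisler and Tarski. The proof follows the scheme of Shelah's solution to a question of Grinblat. It uses a new exhaustive submeasure that behaves like a transfinite iteration. The same submeasure gives, in ZFC, an atomless ccc forcing that adds neither Cohen nor random reals, answering a question of Prikry.

## 1. Introduction

A *submeasure* on a Boolean algebra is a monotone, subadditive, real-valued function vanishing at 0. It is *exhaustive* if it tends to 0 along every disjoint sequence. It is *continuous* if it tends to 0 along every decreasing sequence with infimum 0. A *Maharam algebra* is a complete Boolean algebra with a strictly positive continuous submeasure.

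A cardinal $\kappa$ is *sequential* if some function $2^\kappa\to\mathbb R$ is sequentially continuous but not continuous. A nonzero continuous submeasure on $\mathcal P(\kappa)=2^\kappa$ that vanishes on singletons is such a function. In particular, real-valued measurable cardinals are sequential. The Keisler–Tarski problem [KT] asks whether the least sequential cardinal must be real-valued measurable.

The best previous results are these.

- Mazur [M] proved that no cardinal below the first weakly inaccessible is sequential.
- Antonovskii and Chudnovskii [AC] gave a positive answer under Martin's Axiom.
- Plebanek [P], extending the Kalton–Roberts theorem, gave a positive answer for uniformly exhaustive functionals.
- Balcar, Główczyński and Jech [BGJ] proved that $\kappa$ is sequential if and only if $\mathcal P(\kappa)$ carries a nonzero continuous submeasure vanishing on singletons. See also [BH].

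Talagrand [T] constructed a Maharam algebra that is not a measure algebra. His submeasure is not defined on a power set, and the problem remained open; it is raised again in [U, §1].

**Theorem A.** *Let $\kappa$ be measurable. There is a Maharam algebra that forces the following.*

1. *$\mathfrak c=\kappa$, and $\mathcal P(\kappa)$ carries a continuous submeasure $\sigma$ with $\sigma(\kappa)=1$ whose null ideal is $\kappa$-complete and contains the singletons. In particular, $\mathfrak c$ is sequential.*
2. *Every set of fewer than $\mathfrak c$ reals is Lebesgue null, and no cardinal $\le\mathfrak c$ is real-valued measurable.*

*Suppose also that the ground model satisfies CH and has no other measurable cardinal, as $L[U]$ does. Then in the extension $\mathfrak c$ is the least sequential cardinal and there is no real-valued measurable cardinal.*

The hypothesis is optimal. By [BGJ], a sequential cardinal carries a nontrivial $\aleph_1$-saturated $\sigma$-ideal, and this yields an inner model with a measurable cardinal [So].

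The construction also settles a second problem. Prikry asked whether it is consistent that every nontrivial ccc forcing adds a Cohen or a random real (see [V]). Consistent counterexamples, such as Suslin trees, have long been known. Shelah [Sh1] proved that a Suslin ccc forcing adding an unbounded real adds a Cohen real. Veličković [V] proved it consistent that every atomless weakly distributive ccc forcing adds a splitting real. For the question in the setting of Maharam algebras, see [FV] and [Se, §1].

**Theorem B (ZFC).** *There is an atomless, countably generated Maharam algebra that adds neither random nor Cohen reals.*

We do not decide whether Talagrand's own algebra adds a random real.

**Method.** Shelah [Sh2] takes a measurable cardinal $\kappa$ with embedding $j$, and a ccc iteration $P$. He uses the standard identification of the quotient $\mathcal P(\kappa)/I$ in the extension with $j(P)/j''P$. Since $j$ does not enlarge small supports, $j''P$ can be treated as an initial segment of $j(P)$. The quotient is then a tail iteration of the same kind as $P$, and so it inherits the desired property, in his case $\sigma$-centeredness.

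We apply this idea to the property of carrying a continuous submeasure. This requires a long "iteration" of non-measurable Maharam algebras whose tails still carry continuous submeasures. Finite support iteration cannot work, since it adds Cohen reals, so we build the iteration directly.

The use of sets with many successive large holes is due to Roberts [R] and Farah [Fa]. The power-law weights, the downward recursion and the ultrafilter limit follow Talagrand [T]. The main new ingredient is that the cost of a cover is computed separately along each branch. We do not assume Talagrand's theorem.

## 2. The submeasure

For a linear order $L$, let $\mathrm{Cl}(L)$ be the algebra of clopen subsets of $\Omega=2^L$. Each clopen set depends on a finite set of coordinates, its *support*. If $L\subseteq L'$, we regard $\mathrm{Cl}(L)$ as a subalgebra of $\mathrm{Cl}(L')$.

A clopen set is *determined before $s$* if its support lies strictly below $s$. The *section* of $E$ at $s$ along $z$ is
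$$E[z,s]=\{y:\ (z\restriction{<s})\cup(y\restriction{\ge s})\in E\}.$$
It depends on only finitely many coordinates of $z$, all below $s$. For $k\ge1$ put
$$N_k=2^{9k+18}.$$

Given a submeasure $\nu$, call clopen sets $(H_r)_{r<n}$ a *$\delta$-chain for $\nu$*, with *cuts* $s_0<\dots<s_n$, if each $H_r$ is determined before $s_{r+1}$ and
$$\nu(H_r[z,s_r])>\delta\quad\text{for all }z.$$

**Theorem C.** *There are submeasures $\nu$ on the algebras $\mathrm{Cl}(L)$, for all linear orders $L$, such that $\nu(\Omega)=1$ and the following hold.*

- **(S1)** *$\nu(E)$ is unchanged by flipping a coordinate, and by moving the support of $E$ along an increasing injection into any linear order.*
- **(S2)** *Let $A_0,\dots,A_{n-1}$ be disjoint clopen sets, with $A_r$ determined before $s_r$. If $\nu(E[z,s_r])\le\delta$ for all $r$ and all $z\in A_r$, then $\nu(E\cap\bigcup_rA_r)\le\delta$.*
- **(S3)** *If $(H_r)_{r<N_k}$ is a $2^{-k}$-chain, then $\nu(\Omega\setminus\bigcup_rH_r)\le2^{-k}$.*
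- **(S4)** *If $(H_r)_{r<n}$ is a $\frac14$-chain and $n\ge1$, then $\nu(\bigcap_rH_r)\ge1/(32\sqrt n)$.*
- **(S5)** *If $L$ is well ordered, then $\nu$ is exhaustive.*

We prove (S1)–(S4) in §3 and (S5) in §4.

## 3. The construction

In this section $L=\mathbb Q$. Fix an integer $p\ge1$ until §3.3.

### 3.1. Pieces and covers

By downward recursion on $k$ we define submeasures $\varphi_k$ for $1\le k\le p+1$, and *pieces of level $k$* for $1\le k\le p$. Let $\varphi_{p+1}$ take the value 1 on every nonempty clopen set.

A piece $a$ of level $k$ consists of:

- cuts $q_0<\dots<q_n$ in $\mathbb Q$, where $1\le n\le N_k$;
- a $2^{-k}$-chain $(H_r)_{r<n}$ for $\varphi_{k+1}$ with these cuts;
- a clopen *activation set* $A_a$, determined before $q_0$.

We call $[q_r,q_{r+1})$ a *round* of $a$, and $H_r$ the *hole* of that round. Put
$$n_a=n,\qquad s_a=q_0,\qquad X_a=A_a\setminus\bigcup_{r<n}H_r,\qquad w_a=2^{-k}\sqrt{N_k/n}.$$
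The *weight* $w_a$ satisfies
$$w_a\ge2^{-k},\qquad n_a=2^{7k+18}\,w_a^{-2}.\tag{1}$$

A finite indexed family $\mathcal F$ of pieces *covers* $E$ if $E\subseteq\bigcup_{a\in\mathcal F}X_a$. Its *cost* is
$$\max_{z\in\Omega}\ \sum\{w_a:\ a\in\mathcal F,\ z\in A_a\}.$$
Let $\varphi_k(E)$ be the minimum of 1 and the infimum of the costs of covers of $E$ by pieces of levels $k,\dots,p$.

Each $\varphi_k$ is a submeasure, and $\varphi_1\le\dots\le\varphi_{p+1}$. By downward induction, the construction is invariant under coordinate flips and under order automorphisms of $\mathbb Q$.

**Lemma 1.** *Let $A_i,E_i$ $(i<m)$ be clopen. Suppose that the $A_i$ are disjoint, and that the support of $A_i$ lies entirely below that of $E_i$. Then*
$$\varphi_1\Big(\bigcup_i(A_i\cap E_i)\Big)\le\max_i\varphi_1(E_i).$$

*Proof.* We may assume that the maximum is less than 1. Take a cover of each $E_i$. Apply an automorphism of $\mathbb Q$ that fixes the support of $E_i$ pointwise and moves all cuts of this cover above the support of $A_i$. Then intersect each of its activation sets with $A_i$. The result covers $A_i\cap E_i$. Since the $A_i$ are disjoint, the cost of the union of these families is at most the largest of the original costs. ∎

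### 3.2. Lower bounds

Fix a finite family $\mathcal F$ of pieces. For $a\in\mathcal F$ and $J\subseteq\mathbb Q$, let $\mu_a(J)$ be the fraction of the rounds of $a$ that begin in $J$. For an interval $J$ and $0<f\le1$, define the *load*
$$\Lambda_q^{J,f}(z)=\sum\{w_a:\ a\in\mathcal F,\ \mu_a(J)>f,\ s_a\le q,\ z\in A_a\}.$$
It is nondecreasing in $q$, depends only on $z\restriction{<q}$, and is at most the cost of $\mathcal F$.

The next lemma says that, while the load stays small, we can head for a large set and also escape every piece that spends many rounds on the way.

**Lemma 2.** *Let $J=[s,t)$, $0<f\le1$, $0\le k\le p$ and $x\in\Omega$. Let $H$ be clopen, and suppose that*
$$0\le\eta<2^{-k},\qquad \eta f^{-1/2}<\varphi_{k+1}(H[x,s]).$$
*Then there is $y\in H$, agreeing with $x$ before $s$, with the following property. Suppose that $s<u\le t$, that $z$ agrees with $y$ before $u$, and that $\Lambda^{J,f}_q(z)\le\eta$ for all $q<u$. Then*
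$$\mu_a([s,u))\le2f\quad\text{for every }a\in\mathcal F\text{ with }z\in X_a.$$

*Proof.* Write $\Lambda=\Lambda^{J,f}$, and let
$$\mathcal S=\{a\in\mathcal F:\ \mu_a(J)>f,\ w_a\le\eta\}.$$
Note that $\eta<\sqrt f$. By (1), each $a\in\mathcal S$ has level greater than $k$ and satisfies $fn_a>1$. Hence $m_a=\lceil fn_a\rceil\le2fn_a$. At least $m_a$ rounds of $a$ begin in $J$.

For $a\in\mathcal S$, define a piece $a'$ of the same level. Its rounds are the first $m_a$ rounds of $a$ that begin in $J$. Its holes are the sections $H_r[x,s]$ of the corresponding holes of $a$. Its activation set is
$$\big(A_a\cap\{\Lambda_{s_a}\le\eta\}\big)[x,s].$$
This is a piece, because a section of $H_r[x,s]$ at $q_r\ge s$ is also a section of $H_r$ at $q_r$. Moreover $w_{a'}\le f^{-1/2}w_a$.

Given $v\in\Omega$, consider those $a\in\mathcal S$ with $v\in A_a$ and $\Lambda_{s_a}(v)\le\eta$. All of them are counted in the load at the largest of their starting times $s_a$. So their total weight is at most $\eta$. The family of all $a'$ therefore has cost at most $\eta f^{-1/2}$, and it does not cover $H[x,s]$.

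Choose $y\in H[x,s]\setminus\bigcup_{a\in\mathcal S}X_{a'}$. None of these sets depends on coordinates below $s$, so we may take $y$ to agree with $x$ there. Then $y\in H$.

Let $u$ and $z$ be as in the statement. Suppose that $z\in X_a$ and $\mu_a([s,u))>2f$. Then $s_a<u$, so $w_a\le\Lambda_{s_a}(z)\le\eta$. Thus $a\in\mathcal S$ and $z\in X_{a'}$. More than $m_a$ rounds of $a$ begin in $[s,u)$, so $X_{a'}$ is determined before $u$. Hence $y\in X_{a'}$, a contradiction. ∎

**Lemma 3.**

(a) *$\varphi_1(\Omega)=1$.*

(b) *If $n\ge 1$ and $(K_r)_{r<n}$ is a $\frac14$-chain for $\varphi_1$, then $\varphi_1(\bigcap_rK_r)\ge1/(32\sqrt n)$.*

*Proof.* We prove both parts together. Let $\mathcal F$ have cost $c$, where $c<1$ in case (a) and $c<1/(32\sqrt n)$ in case (b). We construct $z\notin\bigcup_{a\in\mathcal F}X_a$, with $z\in\bigcap_rK_r$ in case (b). Put
$$\eta_k=2^{-3k-6},\qquad f_k=2^{-4k-10},\qquad\text{so that}\quad\eta_kf_k^{-1/2}=2^{-k-1}.$$
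Let $D$ be the finite set of all cuts of members of $\mathcal F$. In case (b), add to $D$ the cuts $t_0<\dots<t_n$ of the given chain. We may assume $D\ne\emptyset$.

**Construction of $z$.** We define $z$ from left to right, together with disjoint intervals called *runs*. Put $z=0$ below $\min D$. Suppose that $z$ has been defined exactly below $s\in D$. Apply the first of the following rules that is applicable. Each rule refers only to the part of $z$ already defined, and $x$ in Lemma 2 is any extension of that part.

*Rule 1.* Suppose we are in case (b) and $s=t_r$ with $r<n$. Apply Lemma 2 with
$$J=[t_r,t_{r+1}),\quad H=K_r,\quad k=0,\quad f=1/(64n),\quad\eta=c.$$
This is allowed because $\eta f^{-1/2}<\frac14$. Copy the resulting $y$ to $z$ on all of $J$, and call $J$ a *compulsory run*.

*Rule 2.* Suppose that some $b\in\mathcal F$, of level $k$ say, has a round $J=[s,t)$ and satisfies the following:

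- $z\in A_b$;
- no earlier run for $b$ was completed;
- $\Lambda_s^{J,f_k}(z)\le\eta_k/2$.

Choose one such $b$. Apply Lemma 2 to the hole of this round, with parameters $k,f_k,\eta_k$, to obtain $y$. Let $u$ be the least of the following points:

- $t$;
- the first $q\in(s,t)$ with $\Lambda_q^{J,f_k}(y)>\eta_k$, if there is one;
- $t_0$, if we are in case (b) and $s<t_0$.

The load jumps only at points of $D$, so $u\in D$. Copy $y$ to $z$ on $[s,u)$, and call $[s,u)$ a *run of level $k$ for $b$*. The run is *completed* if $u=t$. In that case $z$ lies in a hole of $b$, so $z\notin X_b$.

*Rule 3.* Otherwise put $z=0$ from $s$ up to the next point of $D$, or from $s$ onward if there is none.

In case (b) no run crosses $t_0$. So all $n$ compulsory runs occur, and $z\in\bigcap_rK_r$.

**Counting runs.** The pieces $b$ with $z\in A_b$ have total weight less than 1. By (1), fewer than $2^k$ runs of level $k$ are completed.

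If a run $[s,u)$ of level $k$ is stopped by the load, then the pieces $b$ with $z\in A_b$ and $s_b\in(s,u]$ have total weight greater than $\eta_k/2$. These intervals $(s,u]$ are disjoint, so there are at most $2/\eta_k$ such runs. At most one further run is stopped at $t_0$. The number of runs of level $k$ is therefore at most
$$2^k+2/\eta_k+1\le3/\eta_k.$$

**The point $z$ is not covered.** Suppose that $z\in X_a$, where $a\in\mathcal F$ has level $l$. Let $R$ be the union of all runs. The load hypothesis of Lemma 2 holds for every run, so
$$\mu_a(R)\le n\cdot\frac2{64n}+\sum_{k\ge1}\frac3{\eta_k}\cdot2f_k=\frac1{32}+\frac38<\frac12.\tag{2}$$
In case (a) the first term is absent.

Now let $J=[s,t)$ be a round of $a$ with $s\notin R$. Then Rule 3 was applied at $s$. We have $z\in A_a$, and no run for $a$ is ever completed. Since Rule 2 did not apply,
$$\Lambda_s^{J,f_l}(z)>\eta_l/2.$$
Any piece $b$ satisfies $\mu_b(J)>f_l$ for at most $1/f_l$ rounds $J$ of $a$. So the sum of these loads, over all such rounds, is less than $1/f_l$. The number of such rounds is therefore less than
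$$\frac2{\eta_lf_l}=2^{7l+17}.$$
Since $w_a<1$, (1) gives $n_a>2^{7l+18}$. Thus $\mu_a(\mathbb Q\setminus R)<\frac12$. Together with (2), this contradicts $\mu_a(\mathbb Q)=1$. ∎

### 3.3. Proof of (S1)–(S4)

Write $\varphi_k^p$ to show the dependence on $p$. Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers, and put
$$\nu(E)=\lim_{p\to\mathcal U}\varphi_1^p(E).$$
This is a submeasure on $\mathrm{Cl}(\mathbb Q)$ with $\nu(\Omega)=1$. It is invariant under flips and order automorphisms, and it satisfies the inequality of Lemma 1.

For (S2), split each $A_r$ into finitely many clopen sets, determined before $s_r$, on which $E[z,s_r]$ is constant. Then apply that inequality.

A clopen set has only finitely many sections. So a $\delta$-chain for $\nu$ is a $\delta$-chain for $\varphi_1^p$ for $\mathcal U$-almost all $p$. Thus (S4) follows from Lemma 3(b).

For (S3), use $\varphi_1^p\le\varphi_{k+1}^p$. For almost all $p$, the given chain with activation set $\Omega$ is a piece of level $k$ and weight $2^{-k}$. This piece covers $\Omega\setminus\bigcup_rH_r$.

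For an arbitrary $L$, define $\nu(E)$ by moving the support of $E$ increasingly into $\mathbb Q$. The value does not depend on the choice, since finite increasing partial maps of $\mathbb Q$ extend to automorphisms. This gives (S1). Each instance of the submeasure axioms and of (S2)–(S4) involves finitely many points of $L$, so it transfers from $\mathbb Q$. ∎

## 4. Exhaustivity and a Fubini inequality

**Proof of (S5).** We show by induction on the ordinal $\theta$ that $\nu$ is exhaustive on $\mathrm{Cl}(\theta)$. The case $\theta=0$ is trivial. Let $(E_i)_{i<\omega}$ be a disjoint sequence in $\mathrm{Cl}(\theta)$.

Suppose $\theta=\xi+1$. Fixing the last coordinate to be 0 or 1 gives two disjoint sequences $(E_i^0)$ and $(E_i^1)$ in $\mathrm{Cl}(\xi)$. Since $E_i\subseteq E_i^0\cup E_i^1$, we get $\nu(E_i)\to0$.

Suppose $\theta$ is a limit. Fix $k\ge1$, and put $\delta=2^{-k}$, $N=N_k$ and $U_i=E_0\cup\dots\cup E_i$. We choose $0=\xi_0<\dots<\xi_N<\theta$ recursively. Given $\xi_r$, the sets
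$$P_i^r=\{z:\ \nu(U_i[z,\xi_r])>\delta\}\in\mathrm{Cl}(\xi_r)$$
increase with $i$. By exhaustivity on $\mathrm{Cl}(\xi_r)$, there is $i_r$ such that
$$\nu(P_i^r\setminus P_{i_r}^r)\le\delta/N\quad\text{for all }i\ge i_r.$$
Put $H_r=U_{i_r}\cup(\Omega\setminus P^r_{i_r})$. Choose $\xi_{r+1}\in(\xi_r,\theta)$ so that $H_r$ is determined before $\xi_{r+1}$. Then $(H_r)_{r<N}$ is a $\delta$-chain.

Let $i>\max_ri_r$. Since $E_i$ is disjoint from each $U_{i_r}$,
$$E_i\subseteq\Big(\Omega\setminus\bigcup_rH_r\Big)\ \cup\ \bigcup_r(P_i^r\setminus P_{i_r}^r)\ \cup\ \Big(E_i\setminus\bigcap_rP_i^r\Big).$$
The first set has submeasure at most $\delta$ by (S3). So does the second, by the choice of the $i_r$. So does the third, by (S2) applied to $A_r=(\bigcap_{r'<r}P_i^{r'})\setminus P_i^r$ and $s_r=\xi_r$. Thus $\nu(E_i)\le3\delta$ for all large $i$. This completes the proof of Theorem C. ∎

**Lemma 4.** *For $E\in\mathrm{Cl}(L)$, $s\in L$ and $k\ge1$,*
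$$\nu\big(\{z:\nu(E[z,s])>2^{-k}\}\big)\le2^{-k}+N_k\,\nu(E).$$

*Proof.* Call the set on the left $A$. Work in the order consisting of $\{q\in L:q<s\}$ followed by a copy of $\mathbb Q$. For $r<N_k$, obtain $E_r$ from $E$ by keeping the coordinates below $s$ and moving the rest of the support increasingly into $[r,r+1)\subseteq\mathbb Q$.

By (S1), $\nu(E_r)=\nu(E)$, and the sets $E_r\cup(\Omega\setminus A)$ form a $2^{-k}$-chain with cuts $0,1,\dots,N_k$. By (S3), $\nu(A\setminus\bigcup_rE_r)\le2^{-k}$. ∎

### The algebras $\mathbb B_\theta$

By flip invariance, a cylinder fixing one coordinate has submeasure at least $\frac12$. So (S4) gives
$$\nu(C)\ge1/(32\sqrt n)\quad\text{for every cylinder }C\text{ fixing }n\ge1\text{ coordinates}.\tag{3}$$
In particular, $\nu$ is strictly positive. For $k\ge6$ put $\ell_k=4^{k-6}$. Then
$$\frac1{32\sqrt{\ell_k}}>2^{-k},\qquad\sum_{k\ge6}N_k(2/3)^{\ell_k}<\infty.\tag{4}$$

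For an ordinal $\theta$, let $\mathbb B_\theta$ be the completion of $\mathrm{Cl}(\theta)$ in the metric $d(E,F)=\nu(E\triangle F)$. We use the following standard facts [Fr, §393].

- The metric completion of a Boolean algebra under a strictly positive exhaustive submeasure is a Maharam algebra. The extended submeasure is strictly positive and continuous, hence countably subadditive.
- Maharam algebras are ccc and weakly distributive. In particular, they add no Cohen reals.

We still write $\nu$ for the extension. For $\xi<\theta$ we identify $\mathbb B_\xi$ with the closure of $\mathrm{Cl}(\xi)$ in $\mathbb B_\theta$.

Clopen sets are identified with their finite codes, so $\nu$ applies to them in forcing extensions. A generic filter $G\subseteq\mathbb B_\theta$ determines a point $x\in2^\theta$ such that, for clopen $E$, we have $x\in E$ if and only if $E\in G$. We need two observations.

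**(BC)** *If $(b_k)\in V$ and $\sum_k\nu(b_k)<\infty$, then $b_k\in G$ for only finitely many $k$.*

Indeed, $\limsup_kb_k=0$ by countable subadditivity.

**(CR)** *Let $\dot y$ name an element of $2^\omega$, with all values $[\![\dot y(i)=1]\!]$ in $\mathbb B_\xi$, where $\xi\le\theta$. Then $\dot y^G=g(x\restriction\xi)$ for some continuous $g:2^\xi\to2^\omega$ coded in $V$.*

To see this, let $b>0$. Choose $C_i\in\mathrm{Cl}(\xi)$ with $\sum_id(C_i,[\![\dot y(i)=1]\!])<\nu(b)$. Let $g(z)(i)=1$ exactly when $z\in C_i$. Then some nonzero condition below $b$ forces $\dot y=g(\dot x\restriction\xi)$.

## 5. Proof of Theorem A

Let $j:V\to M$ be the ultrapower embedding by a normal measure on $\kappa$, and let $\lambda=j(\kappa)$. Let $G\subseteq\mathbb B_\kappa$ be generic, with generic point $x\in2^\kappa$.

By (S1), $\nu$ is determined by its restriction to $\mathrm{Cl}(\omega)$, and $j$ fixes this restriction. Since $M$ is closed under countable sequences, we can identify $j(\mathbb B_\kappa)$ with $\mathbb B_\lambda$. Also, $j$ fixes the code of each member of $\mathrm{Cl}(\kappa)$ and preserves distances. Hence
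$$j\restriction\mathbb B_\kappa\ \text{ is the inclusion }\ \mathbb B_\kappa\subseteq\mathbb B_\lambda.\tag{5}$$
So, as in [Sh2], the pointwise image of the forcing is an initial segment of its $j$-image. We now put a submeasure on the tail.

### 5.1. The tail submeasure

In $V[G]$, define
$$\rho(E)=\nu(E[x,\kappa])\qquad(E\in\mathrm{Cl}(\lambda)).$$
This is a submeasure on $\mathrm{Cl}(\lambda)$.

**Lemma 5.** *In $V[G]$, $\rho$ extends to a submeasure on the ground-model algebra $\mathbb B_\lambda$ such that:*

(a) *for $b\in\mathbb B_\kappa$, we have $\rho(b)=1$ if $b\in G$, and $\rho(b)=0$ otherwise;*

(b) *if $(b_n)\in V$ decreases to $0$ in $\mathbb B_\lambda$, then $\rho(b_n)\to0$.*

*Proof.* Put $\varepsilon_k=2^{-k}/N_k$. By Lemma 4, for $E\in\mathrm{Cl}(\lambda)$,
$$\nu(E)\le\varepsilon_k\quad\Longrightarrow\quad\nu\big([\![\rho(E)>2^{-k}]\!]\big)\le2^{1-k}.\tag{6}$$
Call a sequence $(E_k)_{k\ge1}\in V$ of clopen sets an *approximation* of $b$ if $d(E_k,b)\le\varepsilon_k/2$ for all $k$. For such a sequence, (6) and (BC) give $\rho(E_k\triangle E_{k+1})\le2^{-k}$ for all large $k$. So we may put
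$$\rho(b)=\lim_k\rho(E_k).$$
The same argument, applied to $E_k\triangle E'_k$, shows that any two approximations give the same limit. In particular this extends the original $\rho$.

Suppose $b\le b'\vee b''$, and take approximations $(E_k)$, $(E'_k)$, $(E''_k)$ of these three elements. Since $3\varepsilon_{k+1}\le\varepsilon_k$, the sets $E_{k+1}\cap(E'_{k+1}\cup E''_{k+1})$ also approximate $b$. Hence $\rho(b)\le\rho(b')+\rho(b'')$, and $\rho$ is a submeasure.

For (a), take an approximation in $\mathrm{Cl}(\kappa)$. Then $\rho(E_k)$ is 1 if $E_k\in G$ and 0 otherwise. By (BC), $E_k\triangle b\notin G$ for all large $k$.

For (b), suppose first that $\nu(b)\le\varepsilon_k/2$. Then $b$ has an approximation with $E_i=\emptyset$ for $i\le k$, and so $\rho(b)\le\sum_{i\ge k}\rho(E_i\triangle E_{i+1})$. By (6),
$$\nu\big([\![\rho(b)>2^{1-k}]\!]\big)\le\sum_{i\ge k}2^{1-i}=2^{2-k}.$$
Now choose in $V$ indices $n(k)$ with $\nu(b_{n(k)})\le\varepsilon_k/2$. By (BC), $\rho(b_{n(k)})\to0$. Monotonicity gives (b). ∎

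### 5.2. A continuous submeasure on $\mathcal P(\kappa)$

Every $A\subseteq\kappa$ in $V[G]$ is represented by a function $a:\kappa\to\mathbb B_\kappa$ in $V$, in the sense that $A=\{\alpha:a(\alpha)\in G\}$. Put
$$a^*=j(a)(\kappa)\in\mathbb B_\lambda,\qquad\sigma(A)=\rho(a^*).$$

Suppose that $a,a',a''$ represent sets with $A\subseteq A'\cup A''$. Some $e\in G$ forces this inclusion, so $e\wedge a(\alpha)\le a'(\alpha)\vee a''(\alpha)$ for all $\alpha$. By elementarity and (5),
$$e\wedge a^*\le(a')^*\vee(a'')^*.$$
Since $\rho(\neg e)=0$, we get $\rho(a^*)\le\rho((a')^*)+\rho((a'')^*)$. Taking $a''=0$ shows that $\sigma$ is well defined and monotone. The general case gives subadditivity. Clearly $\sigma(\kappa)=1$, and $\sigma$ vanishes on bounded subsets of $\kappa$.

Let $(A_n)\in V[G]$ be decreasing with empty intersection. A name for this sequence gives a sequence $(a_n)\in V$ of representatives. Replace $a_n(\alpha)$ by
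$$\bigwedge_{i\le n}a_i(\alpha)\setminus\bigwedge_{i<\omega}a_i(\alpha).$$
The new functions represent the same sets, and $a_n(\alpha)$ decreases to 0 for every $\alpha$. By elementarity, $a_n^*$ decreases to 0. Lemma 5(b) gives $\sigma(A_n)\to0$. Thus $\sigma$ is continuous.

Finally, let $\gamma<\kappa$, and let $(a_i)_{i<\gamma}\in V$ represent a sequence of $\sigma$-null sets. Their union is represented by the pointwise join $a$. Since $j(\gamma)=\gamma$, we have $a^*=\bigvee_{i<\gamma}a_i^*$. By ccc, this is the join of a countable subfamily lying in $V$. Subadditivity and Lemma 5(b) give $\rho(a^*)=0$. So the null ideal of $\sigma$ is $\kappa$-complete.

### 5.3. There is no measure

Partition $\omega$ into consecutive intervals $I_{k,r}$, for $k\ge6$ and $r<N_k$, listed lexicographically, with $|I_{k,r}|=\ell_k$. Call this partition $\mathcal I$. By (4),
$$\sum_{I\in\mathcal I}2^{-|I|}<\infty.\tag{7}$$
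Say that $v,y\in2^\omega$ *match* if $v\restriction I=y\restriction I$ for infinitely many $I\in\mathcal I$. By (7), the reals matching a given real form a Lebesgue null set.

For $\alpha<\kappa$, define $x_\alpha\in2^\omega$ by $x_\alpha(i)=x(\omega\alpha+i)$.

**Lemma 6.** *In $V[G]$, every $y\in2^\omega$ matches $x_\alpha$ for all sufficiently large $\alpha<\kappa$.*

*Proof.* Since $\kappa$ has uncountable cofinality, every countable subset of $\mathbb B_\kappa$ lies in some $\mathbb B_\xi$ with $\xi<\kappa$. By (CR), $y=g(x\restriction\xi)$ for such a $\xi$ and a continuous $g$ coded in $V$. Fix $\alpha$ with $\omega\alpha\ge\xi$, and put
$$H_{k,r}=\{z:\ z(\omega\alpha+i)=g(z\restriction\xi)(i)\text{ for all }i\in I_{k,r}\}.$$
Every section of $H_{k,r}$ at $\omega\alpha+\min I_{k,r}$ is a cylinder fixing $\ell_k$ coordinates. By (3) and (4), $(H_{k,r})_{r<N_k}$ is a $2^{-k}$-chain. By (S3) and (BC), $x\in\bigcup_rH_{k,r}$ for all large $k$. ∎

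Work in $V[G]$, where $\kappa$ is still regular. By Lemma 6, for any set of fewer than $\kappa$ reals there is a single $x_\alpha$ matching all of them. So every such set is null, and $\mathfrak c\ge\kappa$. Since $\mathbb B_\kappa$ is ccc and has size $\kappa=\kappa^{\aleph_0}$ in $V$, we have $\mathfrak c=\kappa$.

Suppose that $\tau\le\kappa$ is real-valued measurable. Let $m$ be a $\tau$-additive probability on $\mathcal P(\tau)$ vanishing on singletons. Since $\tau\le\mathfrak c$, the measure $m$ is atomless (Ulam; see [J, Chapter 10]).

If $\tau<\kappa$, repeated halving gives a map $\tau\to2^\omega$ that sends $m$ to Lebesgue measure. Its range is a non-null set of size less than $\kappa$, which is impossible.

If $\tau=\kappa$, choose $y\in2^\omega$, one interval at a time, so that
$$m\{\alpha:\ x_\alpha\restriction I=y\restriction I\}\le2^{-|I|}\quad\text{for every }I\in\mathcal I.$$
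By (7) and the Borel–Cantelli lemma, $\{\alpha:x_\alpha\text{ matches }y\}$ is $m$-null. By Lemma 6 this set contains a final segment of $\kappa$, so it has measure 1. This contradiction completes the proof of parts 1 and 2.

### 5.4. The last assertion

Assume that $V$ satisfies CH and that $\kappa$ is its only measurable cardinal.

By Ulam's theorem, a real-valued measurable cardinal above $\mathfrak c$ is measurable. By the Lévy–Solovay theorem, forcing of size $\kappa$ creates no measurable cardinal above $\kappa$ [J, Chapter 21]. So $V[G]$ has no real-valued measurable cardinal.

Suppose that $\tau<\kappa$ is sequential in $V[G]$. By the theorem of [BGJ] quoted in §1, some condition $e$ forces that $\dot I$ is a proper $\aleph_1$-saturated $\sigma$-ideal on $\tau$ containing the singletons. In $V$, let
$$I_0=\{A\subseteq\tau:\ e\Vdash\check A\in\dot I\}.$$
This is a proper $\sigma$-ideal containing the singletons.

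It is also $\aleph_1$-saturated. Otherwise there are disjoint sets $A_i$ and conditions $e_i\le e$ forcing $A_i\notin\dot I$, for $i<\omega_1$. By ccc, some condition forces that uncountably many $e_i$ lie in the generic filter. This contradicts the saturation of $\dot I$.

By the Ulam–Tarski theorem [J, Chapter 10], the least cardinal carrying such an ideal is either measurable, or weakly inaccessible and at most $\mathfrak c$. In $V$, neither is possible below $\kappa$. ∎

## 6. Proof of Theorem B

We show that $\mathbb B_\omega$ is the required algebra. It is a countably generated Maharam algebra, so it is ccc and adds no Cohen real. By (S3), for $k\ge2$ every cylinder fixing the first $N_k$ coordinates has submeasure at most $2^{-k}$. Hence $\mathbb B_\omega$ is atomless.

Write $\mathrm{Leb}$ for the usual measure on $2^\omega$.

**Lemma 7.** *Let $\psi_1,\dots,\psi_m$ be submeasures on $\mathrm{Cl}(\omega)$ with $\psi_i(\Omega)=1$, and let $W$ be clopen. There is a clopen $S$ such that $\psi_i(S)\ge\frac12$ for all $i$ and $\mathrm{Leb}(S\cap W)\le\frac23\mathrm{Leb}(W)$.*

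*Proof.* Form $S$ at random, including each cylinder on the first $h$ coordinates independently with probability $\frac12$. The event $\psi_i(S)\ge\frac12$ is increasing in $S$. It has probability at least $\frac12$, because it holds for $S$ or for the complement of $S$.

Increasing events in a finite product of fair coins are positively correlated (the Harris–Kleitman inequality [Kl]). So all $m$ events hold together with probability at least $2^{-m}$, whatever $h$ is. By the weak law of large numbers, the probability that $\mathrm{Leb}(S\cap W)>\frac23\mathrm{Leb}(W)$ tends to 0 as $h\to\infty$. ∎

**Lemma 8.** *Let $g:2^\omega\to2^\omega$ be continuous, let $s<\omega$, and let $k\ge6$. There is a clopen $W$ such that*
$$\mathrm{Leb}(W)\le(2/3)^{\ell_k}\quad\text{and}\quad\nu\big((g^{-1}W)[z,s]\big)>2^{-k}\ \text{ for all }z.$$

*Proof.* We choose integers $s=s_0<\dots<s_{\ell_k}$ and clopen sets $S_r$ for $r<\ell_k$. Given $s_r$, there are only finitely many submeasures of the form
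$$S\mapsto\nu\big((g^{-1}S)[z,s_r]\big),$$
and each gives $\Omega$ the value 1. Apply Lemma 7 to these submeasures and to $\bigcap_{r'<r}S_{r'}$, obtaining $S_r$. Choose $s_{r+1}>s_r$ so that $g^{-1}S_r$ is determined before $s_{r+1}$.

Let $W=\bigcap_rS_r$. Then $\mathrm{Leb}(W)\le(2/3)^{\ell_k}$. For each $z$, the sets $(g^{-1}S_r)[z,s]$ form a $\frac14$-chain with intersection $(g^{-1}W)[z,s]$. Now apply (S4) and (4). ∎

Let $G\subseteq\mathbb B_\omega$ be generic, with generic point $x$, and let $y\in2^\omega\cap V[G]$. By (CR), $y=g(x)$ for a continuous $g$ coded in $V$.

Work in $V$, and fix $k\ge6$. Apply Lemma 8 a total of $N_k$ times, each time increasing $s$ beyond the supports of the preimages already obtained. This gives clopen sets $W_{k,r}$, for $r<N_k$, whose preimages under $g$ form a $2^{-k}$-chain. Put $Y_k=\bigcup_rW_{k,r}$. Then, using (S3),
$$\mathrm{Leb}(Y_k)\le N_k(2/3)^{\ell_k},\qquad\nu(\Omega\setminus g^{-1}Y_k)\le2^{-k}.$$
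By (4), $\limsup_kY_k$ is a Lebesgue null Borel set coded in $V$. By (BC), $y=g(x)$ belongs to $Y_k$ for all large $k$. Hence $y$ is not random over $V$. ∎
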